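# Energy cascades for completely resonant nonlinear wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We study the exchange of energy among the normal modes of the string $u_{tt}-u_{xx}=\varphi(u)$ with fixed ends, for odd analytic $\varphi(u)=\Phi u^3+O(u^5)$, $\Phi\neq0$. Given any finite list of energy spectra, we construct arbitrarily small smooth solutions which take them one after the other, up to a common dilation of the wave numbers and an arbitrarily small error. In particular almost all the energy can be carried to wave numbers $K$ times larger, and this can be done in a time polynomial in $K$. Hence the equilibrium is unstable in every Sobolev space above the energy space, and uniform bounds on Sobolev norms cannot be better than polynomial in time. For the infinite cubic string we show that generic solutions have power growth along a sequence of times. The proof uses long waves of negligible energy to steer a train of short waves. The main difficulty is that the long waves are not an external control: they are strongly nonlinear and must come from the initial datum.*

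## 1. Introduction

The subject of this paper is the nonlinear string
$$u_{tt}-u_{xx}=\varphi(u),\qquad u(t,0)=u(t,\pi)=0,\tag{1.1}$$
with $\varphi(u)=\Phi u^3+O(u^5)$ odd and analytic near the origin, and $\Phi\ne0$ of either sign. For $u=\sum_{m\ge1}u_m(t)\sin mx$ we set
$$E_m(t)=\dot u_m^2+m^2u_m^2,\qquad \|u(t)\|_s^2=\sum_{m\ge1}m^{2s-2}E_m(t).\tag{1.2}$$
Thus $\|u\|_s$ is the norm of $(u,u_t)$ in $H^s\times H^{s-1}$, and $\|u\|_1^2$ is the harmonic energy. All the linear frequencies are integers, so the equation is *completely resonant*. We ask how far the nonlinearity can move the energies $E_m$.

Much is known about regular motions. Periodic solutions with period a rational multiple of $\pi$ were found by Rabinowitz [25]. Small periodic solutions were constructed for a zero-measure set of frequencies in [21], [3], and for a set of large measure by Gentile, Mastropietro and Procesi [13] and by Berti and Bolle [4]. Further branches are described in [11]. Near the first of these solutions the energy stays in the low modes for exponentially long times [2], [24].

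The opposite behaviour, a transfer of energy to high modes, is the object of a well-known question of Bourgain [6]. For $\varphi=-u^3$, Haraux [19, Problem 3.1] has asked since 1976 whether all $H^2$ solutions of (1.1) are bounded.

For the cubic Schrödinger equation on $\mathbb T^2$, arbitrarily large growth of Sobolev norms from small data was proved by Colliander, Keel, Staffilani, Takaoka and Tao [9]. Time estimates and other nonlinearities are treated in [17], [16], and unbounded orbits in the recent preprint [8]. In one dimension unbounded orbits are known for the Szegő equation [14] and the half-wave equation [7]. For wave equations growth has been obtained by modifying the Laplacian [5], by taking small dispersion, that is large data [20], or by adapting a potential and the nonlinearity to the desired growth [15]. We know of no published result of this kind for small solutions of (1.1).

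We shall prove that, up to the choice of a scale, there is no restriction at all on how the energy can be redistributed.

**Definition 1.** *A* spectrum *is a vector $\rho=(\rho_1,\dots,\rho_q)$ with $\rho_h\ge0$ and $\sum\rho_h=1$. We say that $u(t)$ has spectrum $\rho$ on scale $N$, within $\delta\in(0,1/2)$, if*
$$\sum_{h=1}^q\Big|\rho_h-\|u(t)\|_1^{-2}\sum_{|m-hN|\le\delta N}E_m(t)\Big|\le\delta .$$

**Theorem 1.** *Let $\rho^{(0)},\dots,\rho^{(J)}$ be any spectra, and let $0<\delta<1/2$. There are $N\in\mathbb N$, $e_*>0$ and $0=T_0<\dots<T_J$ with the following property. For all $j\in\mathbb N$ and all $0<\mathcal E\le je_*$, equation (1.1) has a smooth solution with $\big|\|u(0)\|_1-\mathcal E\big|\le\delta\mathcal E$ which, at each time $t_i=j^3T_i/\mathcal E^2$, has spectrum $\rho^{(i)}$ on scale $jN$, within $\delta$.*

**Theorem 2.** *For every $s>1$ there is a constant $C$ such that, for all $K\ge2$ and $0<\delta\le1$, there are a smooth solution of (1.1) and a time $t_*$ with*
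$$\|u(0)\|_s\le\delta,\qquad \|u(t_*)\|_s\ge K\delta,\qquad 0<t_*\le K^C\delta^{-2}.\tag{1.3}$$
*Moreover, for some $m_*$, all but a fraction $1/K$ of the energy lies in the modes $m\le m_*$ at time $0$, and in the modes $m\ge Km_*$ at time $t_*$.*

The factor $\delta^{-2}$ is optimal, because $\frac d{dt}\|u\|_s\le C\|u\|_s^3$ for small solutions. Upper bounds on $\|u(t)\|_s$ which are polynomial in $t$, and uniform on small balls of data, are classical (cf. [5]). By (1.3) every such bound must grow at least like $t^{1/C}$. By odd extension, our solutions also solve the wave equation on $\mathbb T^d$, for every $d$.

On the whole line the construction gives growth for individual solutions.

**Theorem 3.** *For every $s>1$ there is $\alpha_s>0$ such that, for a dense $G_\delta$ set of data in $H^s(\mathbb R)\times H^{s-1}(\mathbb R)$, the solution of $u_{tt}-u_{xx}+u^3=0$ satisfies*
$$\limsup_{t\to+\infty}\,t^{-\alpha_s}\|u(t)\|_{H^s(\mathbb R)}=\infty .$$

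Two limitations should be stated. The scale $N$ in Theorem 1 is produced by the proof and cannot be prescribed. In Theorem 2 the solution depends on $K$. So there is no uniform bound in $H^2$, but Haraux's question about a single orbit on the interval remains open.

Our solutions are made of three waves with very different wave numbers. Only the shortest carries appreciable energy.

- The *background* is a slowly modulated solution of the zeroth order Q equation of [13]. It gives a mass to the shorter waves, an effect which appears in [13] through the counterterms.
- The *signal* is a long train of short waves.
- The *pump* is a long wave which crosses the signal while oscillating fast in time. On average it adds a quadratic term to the nonlinearity felt by the signal, with a coefficient that we can choose as a function of time. This lets us switch on one three-wave interaction at a time.

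The pump is found by solving the equation sideways, starting from the position of the signal. Its energy is then bounded by a flux, however long the signal is. The construction is closed by Schauder's theorem, so no stability estimate for the pump is needed.

Several tools come from elsewhere. Selecting a three-wave interaction by an oscillating coefficient is the quasi-phase matching of nonlinear optics [1], and chains of Fibonacci triads are studied in [26]. Sideways solution of the wave equation is a standard device of control theory [27], and the flux identities are those used in [22]. We also use the relative entropy method [10], almost invariant slow manifolds [23], [12], and a Baire argument as in [18], [14].

We end the introduction by rewriting (1.1). As in [13], $\langle F\rangle$ is the average of a periodic function, $\mathbf P[F]=F-\langle F\rangle$, and $\mathbf I[F]$ is the zero-mean primitive of $\mathbf P[F]$. For $\varepsilon>0$ and $j\in\mathbb N$ put
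$$u(t,x)=\varepsilon\big(p(\sigma,j(t+x))-p(\sigma,j(t-x))\big),\qquad \sigma=\nu jt,\qquad \nu=-\frac{\Phi\varepsilon^2}{2j^2},$$
where $p(\sigma,\cdot)$ has zero mean on $\mathbb T=\mathbb R/2\pi\mathbb Z$. Then $u$ solves (1.1) if
$$p_\sigma=-\mathbf I\big[\varphi_\varepsilon(p(\sigma,\xi)-p(\sigma,\xi'))\big],\qquad \xi'=\frac{2\sigma}\nu-\xi,\tag{1.4}$$
with $\varphi_\varepsilon(U)=\varphi(\varepsilon U)/(\Phi\varepsilon^3)=U^3+O(\varepsilon^2U^5)$. Indeed the bracket is odd under $\xi\leftrightarrow\xi'$, so $p_\sigma$ is even and does not contribute to $u_t$. In particular
$$E_{jm}=16\varepsilon^2j^2m^2|\hat p_m|^2,\tag{1.5}$$
and the other energies vanish. We shall work with $\sigma\ge0$. If $\nu<0$ we replace $t$ by $-t$ at the end, which does not affect the $E_m$.

## 2. Signal, background and pump

Fix $s>1$ and an integer $k\ge\max\{4,s+1\}$. Constants $C$ depend only on $s,k,\varphi$. For $X\ge2$ we write $\mathrm{pol}(X)$ for any quantity bounded by $X^C$, and $X\ll Y$ means $Y\ge X^C$ with $C$ large enough. The parameters will be chosen in the order
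$$Q\ll 1/a\le T\ll L\ll\omega\ll R\ll\ell\ll n\ll1/\varepsilon,\tag{2.1}$$
with $L,\ell,n$ integers. We set $N=n\ell$ and $\mathbb T_\ell=\mathbb R/2\pi\ell\mathbb Z$. A small constant $\lambda_0\le1/10$ will be fixed in Section 4.

**Definition 2.** *A* move *with labels $(m_1,m_2)$, where $m_3=m_1+m_2\le q$, is a path $z(\eta)\in[0,\infty)^q$ solving*
$$\begin{aligned}
&m_1z_{m_1}'=-\lambda z_{m_2}z_{m_3},\quad m_2z_{m_2}'=-\lambda z_{m_1}z_{m_3},\quad m_3z_{m_3}'=\lambda z_{m_1}z_{m_2}&&\text{if }m_1<m_2,\\
&z_1'=-\lambda z_1z_2,\quad 4z_2'=\lambda z_1^2&&\text{if }m_1=m_2=1 .
\end{aligned}\tag{2.2}$$
*The other components are constant, and they must vanish if $m_1>1$. The function $\lambda(\eta)$ is smooth, vanishes near the ends of the move, and has $\|\lambda\|_{C^k}\le\lambda_0$. The* frequency *of the move is*
$$\Omega=\Omega(m_1,m_2)=\frac1{m_1}+\frac1{m_2}-\frac1{m_1+m_2}.$$
*A* program *is a continuous path on $[0,S]$, $S\ge1$, made of finitely many moves, with $\sum m^2z_m^2=1$. Its* complexity *is*
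$$Q=\max\Big\{2,\ q,\ S,\ \exp\int_0^S|\lambda|\sum_m\Big(\Omega+\frac1m\Big)z_m\,d\eta\Big\}.$$

Note that (2.2) conserves $\sum m^2z_m^2$, so that $(m^2z_m^2)_{m\le q}$ is a spectrum.

**Lemma 1.** *(i) Any finite list of spectra with $q$ positive entries is visited, in the given order, by some program.*

*(ii) For every $K'\ge2$ there is a program of complexity $Q\le\mathrm{pol}(K')$ which starts on the modes $1,2$ and ends on modes $m\ge K'$.*

From now on a program is fixed. We set $T=S/a$ and
$$\beta(\tau)=-\lambda(a\tau)\sin(2\Omega\tau),\qquad \bar g(\tau,z)=2z+\beta(\tau)z^2+z^3,$$
$$\zeta^0(\tau,y)=2a\sum_{m=1}^qz_m(a\tau)\cos(my+2\tau/m).$$
The first proposition describes the signal.

**Proposition 1.** *Let $\zeta(\tau,y)$, $y\in\mathbb T$, solve $\zeta_\tau=-\mathbf I[\bar g(\tau,\zeta)]$ with $\zeta(0)=\zeta^0(0)$. Then on $[0,T]$*
$$\|\zeta-\zeta^0\|_{H^1(\mathbb T)}\le a^{5/4},\qquad \int_0^T\big(\|(\beta\zeta)_\tau\|_\infty+\|\zeta\zeta_\tau\|_\infty\big)d\tau\le C\log Q.\tag{2.3}$$

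The second says that short waves on top of the background obey a Klein–Gordon equation in light-cone coordinates.

**Proposition 2.** *Let $b\in H^k(\mathbb R)$ be supported in $[-R,R]$, with $\|b\|_{H^k}\le R$, and regard it as a function on $\mathbb T_\ell$. There are $v,\mathcal R\in C([0,T],H^k(\mathbb T_\ell))$, depending continuously on $b$, such that*
$$v_{\tau y}+v+v^3=\mathcal R,\quad v_y(0)=b',\quad \|v\|_{H^k}\le\mathrm{pol}(R),\quad\|\mathcal R\|_{H^k}\le\mathrm{pol}(R)\,\ell^{-1/2}.\tag{2.4}$$
*Moreover (1.4) has a solution $p$ on $[0,NT]$ such that $\tilde p(\tau,y)=p(N\tau,y/N)$ satisfies*
$$\big\langle(\partial_y^i\tilde p-\partial_y^iv)^2\big\rangle\le1/n\tag{2.5}$$
*for $i=1$, $0\le\tau\le T$, and for $\tau=0$, $1\le i\le k-1$. The bounds are uniform in $j$.*

The third says that the signal can be realized by a pump whose size does not depend on $L$.

**Proposition 3.** *One can choose $b$ in Proposition 2 so that*
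$$\big\|\partial_y^iv-\mathbf 1_{[0,2\pi L]}\,\partial_y^i\zeta\big\|_{L^2(\mathbb T_\ell)}\le\mathrm{pol}(T)\tag{2.6}$$
*for $i=1$, $0\le\tau\le T$, and for $\tau=0$, $1\le i\le k$.*

Lemma 1 and Proposition 1 are proved in Section 3, Proposition 3 in Sections 4 and 5, and Proposition 2 in Section 6, which is independent of Sections 3 to 5. The theorems follow in Sections 7 and 8.

## 3. The signal: chains of three-wave interactions

*Proof of Lemma 1.* A move depends on $\lambda$ only through its primitive. It can therefore be run backwards, and it can be performed with $\lambda$ of one sign in a time $C(1+|\int\lambda|)$.

(i) Start from a vector with positive entries, and use the labels $(1,q-1)$ with $\lambda\le0$. Then $z_1$ and $z_{q-1}$ increase, so $z_q$ reaches zero for a finite value of $\int\lambda$. Continuing with $(1,q-2),\dots,(1,1)$ we reach $(1,0,\dots,0)$. Any two positive vectors can be joined through this point.

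(ii) We use the Fibonacci labels $(1,2),(2,3),(3,5),\dots$. During a move put $x_i=\sqrt{m_i}\,z_{m_i}$, and let $\phi=(1+\sqrt5)/2$. Suppose that initially $(x_1^2,x_2^2,x_3^2)=(I,\phi I,0)$. The normalization gives $I\ge1/(Cm_1)$.

The quantities $x_1^2+x_3^2$ and $x_2^2+x_3^2$ are conserved, so $x_2^2\ge(\phi-1)I$. The point $(x_1,x_3)$ rotates with angular velocity $\lambda x_2/\sqrt{m_1m_2m_3}$. Hence, with $\lambda\ge0$ and $\int\lambda\le Cm_1^2$, we reach
$$(x_1^2,x_2^2,x_3^2)=(0,(\phi-1)I,I).$$
The lowest mode is now empty. The ratio of the other two entries is again $1/(\phi-1)=\phi$, so we can iterate.

Since $z_m\le1/m$ and $\Omega\le2/m_1$, each move contributes at most $C$ to the integral which defines $Q$. After $C\log K'$ moves we are done. ∎

The next lemma controls errors both on the circle and on a long interval.

**Lemma 2.** *Let $\hat\zeta$ and $d$ be bounded by $1/2$, with $d(0,\cdot)=0$, and set $D=\bar g(\tau,\hat\zeta+d)-\bar g(\tau,\hat\zeta)$. Assume either $d_\tau=r-\mathbf I[D]$ for $y\in\mathbb T$, or $d_\tau=r-\int_0^yD$ for $y$ in an interval $[0,y_*]$. Then*
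$$\|d(\tau)\|_{L^2}\le C\exp\Big(C\int_0^\tau\Gamma\Big)\int_0^\tau\|r\|_{L^2},$$
*where $\Gamma=\|(\beta\hat\zeta)_\tau\|_\infty+\|\hat\zeta\hat\zeta_\tau\|_\infty+(|\beta'|+\|\hat\zeta_\tau\|_\infty)\|d\|_\infty$.*

*Proof.* Let
$$H=\big(1+\beta\hat\zeta+\tfrac32\hat\zeta^2\big)d^2+\big(\tfrac13\beta+\hat\zeta\big)d^3+\tfrac14d^4 ,$$
so that $\partial H/\partial d=D$. As $1\le\partial_z\bar g\le6$ for $|z|\le1$, we have $d^2/2\le H\le3d^2$ and $|D|\le6|d|$. In the first case $\int D\,\mathbf I[D]=0$, and in the second $\int D\int_0^yD=\frac12(\int D)^2\ge0$. Therefore
$$\frac d{d\tau}\int H\,dy\le\int Dr\,dy+C\Gamma\int H\,dy,$$
and Gronwall's lemma applies. ∎

*Proof of Proposition 1.* The equation for $\zeta$ is an ordinary differential equation for zero-mean functions in $H^1(\mathbb T)$. It conserves $\langle\zeta_y^2\rangle=2a^2$, so $\zeta$ exists on $[0,T]$ and $|\zeta|+|\zeta_\tau|\le Ca$.

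Put $z_{-m}=z_m$ and $\mathrm e_m=e^{i(my+2\tau/m)}$. Then $\zeta^0=a\sum z_m\mathrm e_m$ and $\partial_\tau\mathrm e_m=-2\mathbf I[\mathrm e_m]$. If $m=m'+m''\ne0$, then
$$\mathrm e_{m'}\mathrm e_{m''}=e^{\pm2i\Omega(m_1',m_2')\tau}\,\mathrm e_m,$$
where $(m_1',m_2',m_1'+m_2')$ is the increasing rearrangement of $(|m'|,|m''|,|m|)$. Thus each term of $\mathbf I[\beta(\zeta^0)^2]$ is a slowly varying multiple of some $e^{2i(\pm\Omega(m_1',m_2')\pm\Omega)\tau}\mathrm e_m$.

We claim that, for a nonzero term, the frequency $\pm\Omega(m_1',m_2')\pm\Omega$ can vanish only if $(m_1',m_2')=(m_1,m_2)$. The function $\Omega(\cdot,\cdot)$ is symmetric and strictly decreasing in each argument. If $m_1=1$ the claim follows from $\Omega(1,m_2)>1>\Omega(2,2)$. If $m_1>1$, then $|m'|,|m''|\in\{m_1,m_2,m_3\}$. The pair $(m_1',m_2')$ either consists of two of these numbers or is $\{m_1,m_2-m_1\}$. In every case it is comparable with $(m_1,m_2)$ componentwise, and the claim follows.

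The terms with zero frequency cancel the derivative of the amplitudes $z_m(a\tau)$, by (2.2). For instance, if $m_1<m_2$, the equation for the mode $m_3$ reads
$$z_{m_3}'=\frac i{m_3}\Big(-\frac{i\lambda}2\Big)\,2z_{m_1}z_{m_2}.$$
The other frequencies are nonzero rationals with denominator at most $(2q)^6$. Dividing by them, we obtain a corrector $\zeta^1$ of size $a^2\mathrm{pol}(Q)$ in $C^1$, which vanishes when $\lambda=0$. The function $\hat\zeta=\zeta^0+\zeta^1$ solves the equation up to an error $a^3\mathrm{pol}(Q)$.

We apply Lemma 2 to $d=\zeta-\hat\zeta$, as long as $\|d\|_\infty\le a^{5/4}$. We have
$$\|(\beta\hat\zeta)_\tau\|_\infty+\|\hat\zeta\hat\zeta_\tau\|_\infty\le Ca|\lambda|\sum_m(\Omega+1/m)z_m+a^2\mathrm{pol}(Q).$$
So $\int\Gamma\le C\log Q$, and $\|d\|_{L^2}\le a^2\mathrm{pol}(Q)$. As $\zeta_y$ and $\zeta^0_y$ have the same $L^2$ norm,
$$\|(\zeta-\zeta^0)_y\|_{L^2}^2=2\int\zeta^0_{yy}\,(\zeta-\zeta^0)\,dy\le a^3\mathrm{pol}(Q).$$
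This improves the assumed bound on $d$, and gives the first estimate in (2.3) on all of $[0,T]$. The equation gives $\|d_\tau\|_\infty\le a^2\mathrm{pol}(Q)$, and the second estimate follows. ∎

## 4. The pump: boundary values

Let $g(v)=\mu v+v^3$ and $G(v)=\mu v^2/2+v^4/4$. We need $\mu=1$ for Proposition 3 and $\mu=0$ for Theorem 3. We study
$$v_{\tau y}+g(v)=f\tag{4.1}$$
with a small forcing $f$, first for $0\le y\le y_+=2\pi L+1$.

Put $\gamma(\tau)=\langle\bar g(\tau,\zeta)\rangle=O(a^2)$, so that $\zeta_{\tau y}+\bar g(\tau,\zeta)=\gamma$. By the equation for $\zeta$, the functions $\beta$ and $\gamma$ are bounded by $C$ in $C^k$. We look for $\mathcal U(\theta)=\beta/3+b_1\cos\theta+b_2\cos2\theta$ such that
$$\frac1{2\pi}\int_0^{2\pi}g(\mathcal U(\theta)+z)\,d\theta=\bar g(\tau,z)-\gamma\qquad\text{for all }z.\tag{4.2}$$
This amounts to
$$\mu+\frac{\beta^2}3+\frac32(b_1^2+b_2^2)=2,\qquad \frac{\mu\beta}3+\frac{\beta^3}{27}+\frac\beta2(b_1^2+b_2^2)+\frac34b_1^2b_2=-\gamma .$$
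For $\beta=\gamma=0$ there is the nondegenerate solution $b_1=\sqrt{2(2-\mu)/3}$, $b_2=0$. We fix $\lambda_0$ so small that it continues smoothly to $|\beta|,|\gamma|\le\lambda_0$, with $|\mathcal U|\le2$.

The pump is $U(\tau)=\mathcal U(\omega\tau)$, with parameters $\beta(\tau),\gamma(\tau)$. We impose
$$v(\tau,0)=U(\tau)+\zeta(\tau,0),\qquad v_y(0,y)=\zeta_y(0,y)\quad(0\le y\le y_+).\tag{4.3}$$

**Lemma 3.** *If $\|f\|_{L^2([0,T]\times[0,y_+])}\le1/\omega$, the solution of (4.1), (4.3) exists on this rectangle, and for all $\tau$*
$$\|v-U-\zeta\|_{L^\infty(0,y_+)}+\|v_y-\zeta_y\|_{L^2(0,y_+)}\le\omega^{-1/2}.$$

*Proof.* After integration in $\tau$, (4.1) is an ordinary differential equation in $y$ with values in $C[0,T]$. So it is enough to prove the estimate on any $[0,y_*]$ on which the solution exists. Let $z=v-U$. By continuity in $\tau$ we may assume $|z-\zeta|\le1/T$.

By (4.2),
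$$g(U+z)=\bar g(\tau,z)-\gamma+c_0(\tau)+c_1(\tau)z+c_2(\tau)z^2,$$
where the $c_i$ have primitives of size $CT/\omega$. Define
$$\varpi=\int_0^y\!\!\int_0^\tau\big(f-c_0-c_1z-c_2z^2\big).$$
Integration of (4.1) in $y$ gives $\int|z_\tau|\,d\tau\le\mathrm{pol}(L)$. Integrating by parts in $\tau$, we obtain $\|\varpi_y\|_{L^2}+\|\varpi\|_\infty\le\mathrm{pol}(L)/\omega$.

The function $d=z-\zeta-\varpi$ vanishes for $\tau=0$ and for $y=0$, and
$$d_{\tau y}=-\big(\bar g(\tau,\zeta+d+\varpi)-\bar g(\tau,\zeta)\big).\tag{4.4}$$
Lemma 2 applies with $\hat\zeta=\zeta$ and $|r|\le Cy_+\|\varpi\|_\infty$, and $\int\Gamma\le C\log Q$ by (2.3). Hence $\|d\|_{L^2}\le\mathrm{pol}(L)/\omega$. By (4.4) the same bound holds for $\|d_y\|_{L^2}$, and therefore for $\|d\|_\infty$. This improves the assumed bound and proves the lemma. ∎

## 5. The pump: initial data

We now look for an initial datum which produces the boundary value (4.3). Let $\Sigma=[0,T]\times[-R,y_+]$, and write $\|\cdot\|_\tau$ for the norm of $L^2(0,T)$. Let $\mathcal K$ be the closed convex subset of $L^2(\Sigma)$ defined by
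$$\|(1+|y|)^{1/2}f\|_{L^2(\Sigma)}\le R^{-1/(4k)},\qquad \|\partial_y^if\|_{L^2(\Sigma)}\le1\quad(1\le i\le k).\tag{5.1}$$
For $f\in\mathcal K$ one has $\int\|f\|_\tau\,dy\le1$ and $\sup_y\|f\|_\tau\le C$.

**Lemma 4.** *For $f\in\mathcal K$ there is a solution $v^\flat$ of (4.1), (4.3) on $\Sigma$, which depends continuously on $f$ in $C([-R,y_+],H^1(0,T))$ and has the following properties.*

*(a) $\ \sup|v^\flat|+\sup_y\|v^\flat_\tau\|_\tau+\sup_\tau\int G(v^\flat)\,dy\le\mathrm{pol}(\omega)$.*

*(b) $\ \sup_\tau\|v^\flat_y\|_{L^2(-R,0)}+\sum_{i=2}^{k+1}\big\|\sup_\tau|\partial_y^iv^\flat|\big\|_{L^2(-R,0)}\le\mathrm{pol}(T)$. On $(0,y_+)$ the same holds with $\mathrm{pol}(L)$.*

*(c) If $\mu=1$, then $\ \|v^\flat(\cdot,y)\|_\tau^2+\sup_\tau\int_{-R}^y(v^\flat_y)^2\le\mathrm{pol}(\omega)/(1+|y|)$.*

*Proof.* Let $y_1=1/(C_1T)$ with $C_1$ large. Let $\psi$ be a smooth cutoff on the scale $y_1$, equal to $0$ for $y\ge0$ and to $1$ for $y\le-y_1$. Starting from the value (4.3) at $y=0$, we solve in $H^1(0,T)$ the ordinary differential equation
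$$v_y=(1-\psi)\,\zeta_y(0,y)+\psi\Big(v(T,y)+\int_0^T(g(v)-f)\,d\tau'\Big)-\int_0^\tau(g(v)-f)\,d\tau'.\tag{5.2}$$
It implies (4.1). For $y\ge0$ its solution is that of Lemma 3.

On $[-y_1,0]$ we have $|v_y|\le CT$ as long as $|v|\le4$. So $|v|\le4$ there, and $\|v_\tau\|_\tau\le\mathrm{pol}(\omega)$ on $[-y_1,y_+]$ by (4.1). For $y\le-y_1$, (5.2) gives $v_y(T,y)=v(T,y)$, hence $v(T,y)=O(e^y)$.

In this last region we use the identities
$$\partial_y\frac{v_\tau^2}2+\partial_\tau G(v)=fv_\tau,\qquad \partial_\tau\frac{v_y^2}2+\partial_yG(v)=fv_y.\tag{5.3}$$
Integration of the first one over $[\tau,T]\times[y,-y_1]$ gives
$$\frac12\int_\tau^Tv_\tau^2(\tau',y)\,d\tau'+\int_y^{-y_1}G(v(\tau,y'))\,dy'\le\mathrm{pol}(\omega)+\sup_{y'\ge y}\|v_\tau(\cdot,y')\|_\tau .$$
This proves (a), and with it existence on $\Sigma$ and continuous dependence.

Integration of the second one over $[\tau,T]\times[y,y']$, with $y\le y'\le-y_1$, and Young's inequality give
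$$\sup_\tau\int_y^{y'}v_y^2+\int_0^TG(v(\tau,y))\,d\tau\le C\int_0^TG(v(\tau,y'))\,d\tau+\frac{CT}{1+|y'|}.\tag{5.4}$$
For $y_0\le-1$, averaging over $y'\in[y_0,y_0/2]$ and using (a) proves (c) at the point $y_0$. For $y_0\ge-1$, (c) follows from (a) and (b).

The choice $y'=-y_1$ in (5.4) gives the bound on $v_y$ in (b). It also gives $\int_0^TG(v)\,d\tau\le CT$ for all $y$. Hence $g'(v)$ and $g''(v)$ are bounded by $C\sqrt T$ in $L^2(0,T)$, independently of $\omega$ and $L$.

Now differentiate (5.2) $i$ times, $1\le i\le k$. Each term of $\partial_y^ig(v)$ is one of $g'(v),g''(v),g'''(v)$ times at most three factors $\partial_y^{i'}v$, with $1\le i'\le i$. All these factors but one have order at most $i-1$. By induction and Sobolev's inequality in $y$ they are bounded by $\mathrm{pol}(T)$. Thus, for $y\le0$,
$$\sup_\tau|\partial_y^{i+1}v|\le\mathrm{pol}(T)\Big(e^y+\sum_{i'=1}^i\|\partial_y^{i'}v\|_\tau+\sum_{i'=0}^i\|\partial_y^{i'}f\|_\tau\Big).$$
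This proves (b) by induction. The argument on $(0,y_+)$ is the same. ∎

For the rest of the section $\mu=1$. The function $v^\flat$ does not vanish at $y=-R$, whereas almost nothing will enter there in the true solution. We correct this by a linear wave. The following lemma is proved in Appendix A2.

**Lemma 5.** *For $h\in H^1(0,T)$ there is a solution $v^\sharp$ of $v_{\tau y}+v=0$ on $[0,T]\times[-R,\infty)$, linear in $h$, with $v^\sharp(\cdot,-R)=h$ and*
$$\|v^\sharp\|_\tau\le C\|h\|_\tau,\qquad\|v^\sharp_\tau\|_\tau\le C\|h\|_{H^1},\qquad\sup_\tau\|\partial_y^iv^\sharp\|_{L^2_y}\le\mathrm{pol}(T)\|h\|_\tau\quad(1\le i\le k+1),$$
$$\|v^\sharp\|_{L^4_yL^\infty_\tau}\le C\|h\|_\tau^{1/4}\|h\|_{H^1}^{3/4}.\tag{5.5}$$

*Proof of Proposition 3.* We construct a map $f\mapsto f^*$ of $\mathcal K$ into itself.

*The datum.* Given $f$, take $v^\flat$ from Lemma 4 and $v^\sharp$ from Lemma 5 with $h=-v^\flat(\cdot,-R)$. Then $\|h\|_\tau\le\mathrm{pol}(\omega)R^{-1/2}$ and $\|h\|_{H^1}\le\mathrm{pol}(\omega)$. The function $w_0=v^\flat+v^\sharp$ vanishes at $y=-R$.

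Let $\Delta=R^{-1/(2k)}$, and let $\chi$ be smooth, equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Set
$$d(y)=\chi\Big(\frac{y+R}\Delta\Big)w_0(0,y),\qquad w=w_0-d,\qquad b(y)=\chi(y-2\pi L)\,w(0,y).$$
On $[-R,-R+1]$ the function $\partial_yw_0(0,\cdot)$ has $L^2$ norm at most $\mathrm{pol}(\omega)\Delta^k$ and $H^k$ norm at most $\mathrm{pol}(\omega)$. Interpolation and Poincaré's inequality give
$$\|\partial_y^id\|_{L^2}\le\mathrm{pol}(\omega)\,\Delta^{k+1-i},\qquad0\le i\le k.\tag{5.6}$$
Also, $v^\sharp$ and its first $k$ derivatives in $y$ are bounded by $\mathrm{pol}(\omega)R^{-1/4}$.

Extended by zero, $b$ satisfies the hypotheses of Proposition 2. By Lemma 4(b), Lemma 5 and (5.6), the estimate (2.6) holds at $\tau=0$.

*The inflow.* Let $v,\mathcal R$ be given by Proposition 2, and put $h_0(\tau)=v(\tau,-R)$. Integrate the second identity (5.3) over $[0,T]\times[y,-R]$, with $-R-\ell\le y\le-R$. As $v_y(0,\cdot)=0$ there,
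$$\int_0^TG(h_0)\,d\tau\le\int_0^TG(v(\tau,y))\,d\tau+\mathrm{pol}(R)\,\ell^{-1/2}.$$
Averaging over $y$ gives $\|h_0\|_\tau\le\mathrm{pol}(R)\ell^{-1/4}$.

So $\tilde v=v-h_0$ vanishes at $y=-R$, equals $b$ at $\tau=0$, and solves
$$\tilde v_{\tau y}+g(\tilde v)=f_0,\qquad f_0=\mathcal R+g(v-h_0)-g(v).$$
The norm of $f_0$ in $L^2_\tau H^k_y(\Sigma)$ is at most $\mathrm{pol}(R)\ell^{-1/4}\le R^{-2}$.

*The map.* Define
$$f^*=f_0+d+(v^\flat)^3-w^3,\qquad\text{so that}\qquad w_{\tau y}+g(w)=f_0+f-f^*.\tag{5.7}$$
We have $|f^*-f_0|\le\mathrm{pol}(\omega)|d|+C\big((v^\flat)^2+(v^\sharp)^2\big)|v^\sharp|$. Lemmas 4 and 5 and the inequality $\|F\|_\infty^2\le C\|F\|_\tau\|F\|_{H^1}$ give
$$\int_0^T\big((v^\flat)^4+(v^\sharp)^4\big)d\tau\le\mathrm{pol}(\omega)(1+|y|)^{-3/2}.$$
Therefore, by (5.6) and (5.5),
$$\begin{aligned}
\|(1+|y|)^{1/2}(f^*-f_0)\|^2_{L^2(\Sigma)}&\le\mathrm{pol}(\omega)\Big(\Delta^2+\int_{-R}^{y_+}\frac{\sup_\tau|v^\sharp|^2}{(1+|y|)^{1/2}}\,dy\Big)\\
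&\le\mathrm{pol}(\omega)\big(R^{-1/k}+R^{-1/4}\sqrt{\log R}\big).
\end{aligned}$$
This gives the first condition in (5.1).

For the second, note that $v^\flat$ is bounded by $\mathrm{pol}(\omega)$ in $L^\infty_\tau H^k_y$, and $v^\sharp$ in $L^2_\tau H^k_y$. Every monomial of $f^*-f_0$ contains a factor $d$, which is small in $H^k$, or a factor $v^\sharp$, which is small in $W^{k,\infty}_y$. So $\|f^*-f_0\|_{L^2_\tau H^k_y}\le\mathrm{pol}(\omega)\Delta$, and $f^*\in\mathcal K$.

*The fixed point.* The data $b$ range in a bounded set of $H^{k+1}$, so the map $f\mapsto b\in H^k$ is continuous and compact. The same then holds for $f\mapsto f_0$. The function $f^*-f_0$ depends continuously on $f$ and is bounded in $H^1(\Sigma)$. By Schauder's theorem there is $f\in\mathcal K$ with $f^*=f$.

By (5.7), $w$ and $\tilde v$ then solve the same equation on $[0,T]\times[-R,2\pi L]$, with the same values at $\tau=0$ and at $y=-R$. Hence they coincide there. Lemmas 3 and 5 give $\|v_y-\zeta_y\|_{L^2(0,2\pi L)}\le2\omega^{-1/2}$.

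Finally, $\int_0^{2\pi L}\zeta_y^2$ is constant in $\tau$, and by (2.4) the integral $\int_{\mathbb T_\ell}v_y^2$ varies by less than $1$. So the energy outside $[0,2\pi L]$ remains bounded by $\mathrm{pol}(T)$. This proves (2.6). ∎

## 6. The background: generation of the mass

We prove Proposition 2. The time interval is long, of length about $n$, and the short waves may be unstable. We therefore build an approximate solution with exponentially small error, and show that errors grow at a smaller exponential rate.

For a zero-mean function $A$ on $\mathbb T$ and scalars $\alpha,e,c,\varsigma$, define
$$\mathcal F_0(\alpha,e;A,c,\varsigma)=\Big(cA'+\mathbf I\big[A^3+(3\langle A^2\rangle+6\alpha)A\big]-\varsigma A,\ \ \langle A'^2\rangle-e,\ \ \langle AA_0'\rangle\Big).$$
Here $A_0$ is given by the following lemma, proved in Appendix A1.

**Lemma 6.** *There are $c_0>0$ and a real analytic zero-mean $A_0$ with*
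$$c_0A_0''+\mathbf P[A_0^3]+3\langle A_0^2\rangle A_0=0,\qquad6\langle A_0^2\rangle=1,\tag{6.1}$$
*and with the following properties, where $e_0=\langle A_0'^2\rangle$.*

*(i) The operator $\mathcal Lh=-c_0h''-3\mathbf P[A_0^2h]-3\langle A_0^2\rangle h-6\langle A_0h\rangle A_0$ is coercive in $H^1$ on the zero-mean functions with $\langle A_0'h\rangle=\langle A_0'h'\rangle=0$.*

*(ii) The derivative of $\mathcal F_0$ in $(A,c,\varsigma)$ is invertible at $(0,e_0;A_0,c_0,0)$. Here $A'$ and the first component of $\mathcal F_0$ are measured in the norm $\sum e^{\kappa|m|}|\hat F_m|$, for a small $\kappa>0$.*

For $(\alpha,e)$ near $(0,e_0)$ we obtain zeros $(A_{\alpha,e},c_{\alpha,e},0)$ of $\mathcal F_0$. That $\varsigma=0$ follows on multiplying the first component by $A''$ and averaging. The effective mass will be
$$M(\alpha,e)=6\langle A_{\alpha,e}^2\rangle+3\alpha,\qquad M(0,e_0)=1 .$$

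**The lifted equation.** We look for
$$p(\sigma,\xi)=P(\sigma;\ \xi+\theta,\ n\xi,\ \xi'+\theta,\ n\xi'),\qquad \theta_\sigma=c(\sigma),\tag{6.2}$$
where $P$ is a function of $(\vartheta_1,\dots,\vartheta_4)\in\mathbb T^4$, with Fourier labels $(m,l,m',l')$. We use the algebra norm
$$\|P\|=C\sum_{m,m'}e^{\kappa(|m|+|m'|)}\|P_{m,m'}\|_{H^k(\mathbb T^2)}.$$
For $i\le k-1$ the function (6.2) has $H^i(\mathbb T)$ norm at most $Cn^i\|P\|$.

Call a label *admissible* if $(m,l)\ne(m',l')$, and either $|m|,|m'|<n/4$ or $l=m'=l'=0$. We let $P$ have only admissible labels. Let $\mathbf I_n$ multiply admissible modes by $1/\big(i(m-m'+n(l-l'))\big)$ and annihilate the others.

Let $P^*$ be $P$ with $(\vartheta_1,\vartheta_2)$ and $(\vartheta_3,\vartheta_4)$ exchanged. Put $D=\partial_1+n\partial_2$, $D'=\partial_3+n\partial_4$ and $F=\varphi_\varepsilon(P-P^*)$. If
$$P_\sigma+c(\partial_1+\partial_3)P+\frac2\nu D'P+\mathbf I_nF=0,\tag{6.3}$$
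then (6.2) solves (1.4) up to an error $Ce^{-\kappa n/4}\|F\|$ in $H^1$.

Write
$$P=P_0+n^{-2}\widetilde W,\qquad P_0=V(\vartheta_2)+A(\vartheta_1)+n^{-2/3}W(\vartheta_1,\vartheta_2).$$
Here $W$ has labels with $ml\ne0$, and $\widetilde W$ has labels with $(m',l')\ne0$. Denote by $F_V,F_A,F_W,F_{\widetilde W}$ the corresponding parts of $F$, and by $\bar F$ its average over $\vartheta_3,\vartheta_4$.

Set $B=n^{1/200}$. For $\|V\|\le2B$ and bounded $A,W,\widetilde W$,
$$\bar F=P_0^3+3\langle P_0^2\rangle P_0-\langle P_0^3\rangle+O(n^{-2}B^5).\tag{6.4}$$

We add a term $\varsigma A$ to the right side of (6.3), and impose two scalar constraints. We obtain a system for slow variables $x=(V,e)$,
$$V_\sigma=-n^{-1}\mathbf I[F_V],\qquad e_\sigma=-2\langle\bar F\,\partial_1P_0\rangle,\tag{6.5}$$
and fast variables $X=(A,W,\widetilde W,c,\varsigma)$,
$$\begin{aligned}
&cA'+\mathbf I[F_A]-\varsigma A=-A_\sigma,\qquad\langle\partial_1P_0\,DP_0\rangle=e,\qquad\langle AA_0'\rangle=0,\\
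&c\,\partial_1W+n^{2/3}\mathbf I_nF_W=-W_\sigma,\\
&\widetilde W+\tfrac\nu2D'^{-1}\big(c(\partial_1+\partial_3)\widetilde W+n^2\mathbf I_nF_{\widetilde W}\big)=-\tfrac\nu2D'^{-1}\widetilde W_\sigma .
\end{aligned}\tag{6.6}$$
We abbreviate these as $x_\sigma=\mathcal G(x,X)$ and $\mathcal F(x,X)=\mathcal JX_\sigma$. The norm of $X$ is $\|A'\|+\|\partial_1W\|+\|\widetilde W\|+|c|+|\varsigma|$, and $\|\mathcal J\|\le1$.

The leading terms of (6.4) do not contribute to $e_\sigma$. Hence
$$|e_\sigma|\le CB^5n^{-2},\qquad\|\mathcal G\|\le CB^3n^{-1}.\tag{6.7}$$
We have $|\mathbf I_n|\le2/n$ on the labels of $W$, and $|D'^{-1}|\le1$ on those of $\widetilde W$. Also $\langle\partial_1P_0\,DP_0\rangle=\langle A'^2\rangle+O(n^{-1/3})$. Thus, with $\alpha=\langle V^2\rangle$,
$$\mathcal F(x,X)=\big(\mathcal F_0(\alpha,e;A,c,\varsigma),\ c\,\partial_1W,\ \widetilde W\big)+O(n^{-1/4}).\tag{6.8}$$
All these maps are analytic, and the bounds hold for complex arguments.

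For a small constant $\alpha_0$, let $\mathcal D$ be the set of real $x$ with $\|V\|\le B$, $\langle V^2\rangle\le\alpha_0$ and $|e-e_0|\le\alpha_0$.

**Lemma 7.** *There is a real analytic map*
$$X_*(x)=(A_{\alpha,e},0,0,c_{\alpha,e},0)+O(n^{-1/4}),\qquad x\in\mathcal D,$$
*with the following property. If $x_\sigma=\mathcal G(x,X_*(x))$ and $x$ stays in $\mathcal D$, then (6.2) solves (1.4) up to an error $\exp(-n^{0.97})$ in $H^1$.*

*Proof.* Let $\mathcal D_r$ be the complex $r$-neighbourhood of $\mathcal D$. For $r=\alpha_0/(CB)$ one has $|\langle V^2\rangle|\le2\alpha_0$ on $\mathcal D_r$. By (6.8) and Lemma 6(ii), for $x\in\mathcal D_r$ and small $Y$ the equation $\mathcal F(x,X)=\mathcal JY$ has an analytic solution
$$X=\Psi(x,Y)=(A_{\alpha,e},0,0,c_{\alpha,e},0)+O(n^{-1/4}+\|Y\|),$$
which is Lipschitz in $Y$ with a constant independent of $n$. Define
$$Y^{-1}=0,\qquad X^i(x)=\Psi(x,Y^{i-1}(x)),\qquad Y^i(x)=dX^i(x)\,\mathcal G(x,X^i(x)).$$

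Let $i_*$ be an integer and $r_i=\frac r2\big(1-\frac i{2i_*}\big)$. Let $\delta_i$ be the supremum of $\|Y^i-Y^{i-1}\|$ on $\mathcal D_{r_i}$. Cauchy's estimate and (6.7) give $\delta_0\le CB^4/n$. On $\mathcal D_{r_{i+1}}$ Cauchy's estimate gives $\|dX^i\|\le Ci_*B$ and $\|dX^{i+1}-dX^i\|\le Ci_*B\delta_i$. Therefore
$$\delta_{i+1}\le C_2\,i_*B^4n^{-1}\,\delta_i .$$
Choose $i_*=\lfloor n/(2C_2B^4)\rfloor\ge n^{0.98}/C$, and put $X_*=X^{i_*}$. Then (6.6) holds exactly with $Y^{i_*-1}$ in place of $X_\sigma=Y^{i_*}$, and the two differ by at most $2^{-i_*}$.

It remains to bound $\varsigma$. We have
$$\partial_\sigma P_0=-c\,\partial_1P_0-\mathbf I_n\bar F+\varsigma A+O(2^{-i_*}).$$
Differentiating the constraint $\langle\partial_1P_0\,DP_0\rangle=e$ gives
$$e_\sigma=-2\langle\bar F\,\partial_1P_0\rangle+2\varsigma\langle A'^2\rangle+O(n2^{-i_*}).$$
By (6.5), $|\varsigma|\le Cn2^{-i_*}$. So (6.3) holds up to an error of this size. ∎

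**The reduced flow.** Start the flow of Lemma 7 from $V(\vartheta)=b(\ell\vartheta)-\langle b\rangle$, $e=e_0$, and set $v(\tau,y)=V(N\tau,y/\ell)$. Note that $NT\le nB$. As long as $x\in\mathcal D$ and $\tau\le T$, (6.7) gives $|e-e_0|\le n^{-1/2}$. By (6.4), (6.5) and Lemma 7,
$$v_{\tau y}+\mathbf P[v^3]+M(\langle v^2\rangle,e_0)\,v=O(n^{-1/6})\qquad\text{in }H^k(\mathbb T_\ell).\tag{6.9}$$

Without the error term, (6.9) conserves
$$\int v_y^2\,dy\qquad\text{and}\qquad\frac14\int v^4\,dy+\pi\ell\int_0^{\langle v^2\rangle}M(\alpha,e_0)\,d\alpha .$$
With it, these quantities change by at most $\mathrm{pol}(\ell)B^3n^{-1/6}\le1$. Since $M\ge1/2$, we get $\|v\|_{H^1}\le\mathrm{pol}(R)$. Differentiating (6.9) in $y$ and integrating in $\tau$ gives inductively $\|v\|_{H^k}\le\mathrm{pol}(R)$.

Hence $\|V\|\le\mathrm{pol}(\ell)<B$ and $\langle v^2\rangle\le\mathrm{pol}(R)/\ell<\alpha_0$, so $x$ stays in $\mathcal D$ up to $\tau=T$. Since
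$$\mathcal R=\langle v^3\rangle+(1-M)v+O(n^{-1/6}),$$
(2.4) follows. The dependence on $b$ is continuous because the vector field is analytic.

**Stability.** Let $p^{\rm app}$ be the corresponding function (6.2). The linearization of (1.4) along it is $r_\sigma=\mathcal Br$, with
$$\mathcal Br=-\mathbf I\big[\varphi_\varepsilon'\big(p^{\rm app}(\xi)-p^{\rm app}(\xi')\big)\,\big(r(\xi)-r(\xi')\big)\big],\qquad\|\mathcal B\|_{L^2\to H^1}\le CB^2 .$$

**Lemma 8.** *On $[0,NT]$ the propagator of $\mathcal B$ has norm at most $\exp(n^{0.96})$ in $H^1$.*

*Proof.* Consider an interval $[\sigma_0,\sigma_0+\Theta]$ with $\Theta=n^{1/20}$. Freeze $V,\alpha,e$ at $\sigma_0$, and write $A_*=A_{\alpha,e}$, $c_*=c_{\alpha,e}$. By (6.7) and Lemma 7, $p^{\rm app}$ is uniformly within $C\Theta n^{-1/4}$ of
$$p_*=A_*\big(\xi+\theta(\sigma_0)+c_*(\sigma-\sigma_0)\big)+V(n\xi).$$
We compare $\mathcal B$, as an operator on zero-mean functions in $H^{1/2}$, with
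$$\begin{aligned}
\mathcal B_1r&=-3\mathbf I\big[(p_*(\xi)-p_*(\xi'))^2(r(\xi)-r(\xi'))\big],\\
\mathcal B_2r&=-3\mathbf I\big[(p_*^2+\langle p_*^2\rangle)r+2\langle p_*r\rangle p_*\big],\\
\mathcal B_3r&=-3\mathbf I\big[(A_*^2+\langle A_*^2\rangle+2\alpha)r+2\langle A_*r\rangle A_*\big].
\end{aligned}$$

First, $\|\mathcal B-\mathcal B_1\|\le CB\Theta n^{-1/4}$.

Second, $\mathcal B_2$ is the average of $\mathcal B_1$ over the fast angle $\sigma/\nu$. So $\mathcal B_1-\mathcal B_2$ has a primitive in $\sigma$ of norm at most $C|\nu|\Theta B^2$.

Third, $\|\mathcal B_2-\mathcal B_3\|\le CB^2n^{-1/4}$. Indeed $\|V(n\cdot)\|_{H^{-1/2}}\le CBn^{-1/2}$. The function $\Xi=p_*^2-A_*^2-\alpha$ is bounded by $CB^2$, and its primitive on $[0,2\pi]$ is bounded by $CB^2/n$. Split $r,r_1\in H^{1/2}$ at the wave number $\sqrt n$, and integrate by parts in the product of the low parts. This gives
$$|\langle\Xi\,rr_1\rangle|\le CB^2n^{-1/4}\|r\|_{H^{1/2}}\|r_1\|_{H^{1/2}}.$$

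In the frame moving with $A_*$, the equation $r_\sigma=\mathcal B_3r$ reads $r_\sigma=\mathbf I[\mathcal L_*r]$. Here $\mathcal L_*$ is symmetric, close to $\mathcal L$, and $\mathcal L_*A_*'=0$. So $\langle r\mathcal L_*r\rangle$ and $\langle A_*'r'\rangle$ are conserved. By Lemma 6(i), the part of $r$ orthogonal to $A_*'$ stays bounded in $H^1$. The component along $A_*'$ therefore grows at most linearly. Applying Duhamel's formula to $r-r(\sigma_0)$, and using that $\mathcal B_3$ maps $L^2$ into $H^1$, we bound the propagator of $\mathcal B_3$ by $C\Theta^2$ in $H^{1/2}$.

Now treat $\mathcal B-\mathcal B_3$ by Duhamel's formula, integrating by parts the term $\mathcal B_1-\mathcal B_2$. Since $\Theta^3\cdot B^2\Theta n^{-1/4}=n^{-1/25}$ and $n\ll1/|\nu|$, the perturbation is absorbed. So the propagator of $\mathcal B$ is also bounded by $C\Theta^2$ on our interval.

The interval $[0,NT]$ is covered by $n^{0.955}+1$ such intervals. Multiplying the bounds gives an estimate in $H^{1/2}$. Passing to $H^1$ through the equation costs a further factor $CB^2NT$. ∎

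Let $p$ solve (1.4) with $p(0)=p^{\rm app}(0)$. The difference $r=p-p^{\rm app}$ satisfies, in $H^1$,
$$r_\sigma=\mathcal Br+O\big(B\|r\|_{H^1}^2\big)+O\big(\exp(-n^{0.97})\big).$$
By Lemma 8 and a continuity argument, $p$ exists on $[0,NT]$ and $\|r\|_{H^1}\le\exp(-2n^{0.96})$. In the variable $y=N\xi$, the derivatives of $p^{\rm app}-V$ of orders $1$ to $k-1$ have mean square at most $Cn^{-4/3}$. This gives (2.5) and completes the proof of Proposition 2.

## 7. Proof of Theorems 1 and 2

Take $b$ from Proposition 3 and $p$ from Proposition 2. The function $\mathbf 1_{[0,2\pi L]}\zeta^0_y$ has squared norm $4\pi La^2$ in $L^2(\mathbb T_\ell)$. Since $T\ll L$, the estimates (2.3), (2.5) and (2.6) show that, for all $\tau\in[0,T]$, it approximates $\partial_y\tilde p$ with relative error $Ca^{1/4}$ in $L^2$.

The function $\mathbf 1_{[0,2\pi L]}e^{ihy}$ has all but a fraction $C/(aL)$ of its squared norm at wave numbers within $a$ of $h$. By (1.5), at the time
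$$t=\frac{2jN\tau}{|\Phi|\varepsilon^2}\tag{7.1}$$
the solution $u$ therefore has spectrum $(h^2z_h^2(a\tau))_{h\le q}$ on scale $jN$, within $a^{1/5}$. Moreover
$$\|u(t)\|_1=\big(1+O(a^{1/4})\big)\,\Upsilon\varepsilon j,\qquad\Upsilon=4aN\sqrt{L/\ell}\ge1 .\tag{7.2}$$

The flow is continuous in the energy norm. So we may replace the initial datum by a trigonometric polynomial, close to it in $\|\cdot\|_{k-1}$, without affecting these statements. The solution is then smooth, since $\varphi$ is odd.

*Proof of Theorem 1.* Approximate the given spectra by spectra with $q\ge2$ positive entries, and use the program of Lemma 1(i), with $a$ small in terms of $\delta$. Choose $\varepsilon=\mathcal E/(\Upsilon j)$. For small $e_*$ this is allowed by (2.1), and (7.1) has the stated form. ∎

*Proof of Theorem 2.* Use the program of Lemma 1(ii), with $K'=(C_3K)^{s/(s-1)}$ and $C_3$ large. Take each of $1/a,L,\dots,n$ to be a fixed power of the preceding parameter in (2.1), rounded up. All of them are then $\mathrm{pol}(K)$, and the construction works for $\varepsilon\le\varepsilon_0$, where $1/\varepsilon_0\le\mathrm{pol}(K)$.

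The function $\zeta(0)$ has only the modes $1$ and $2$. By (2.5), (2.6) at $\tau=0$ and interpolation,
$$\|u(0)\|_s\le C_4(jN)^{s-1}\Upsilon\varepsilon j .$$
At the final time $t_*$, all but a fraction $a^{1/5}\le1/K$ of the energy lies above $(K'-1)jN$. Hence
$$\|u(t_*)\|_s\ge C^{-1}(K'jN)^{s-1}\Upsilon\varepsilon j .$$

Choose $j=\lceil1/\varepsilon_0\rceil$, and then $\varepsilon$ so that $C_4(jN)^{s-1}\Upsilon\varepsilon j=\delta$, where we may assume $C_4\ge1$. Then $\varepsilon\le\varepsilon_0$ and $1/\varepsilon\le\mathrm{pol}(K)/\delta$. Now (1.3) follows from (7.1), and the last assertion holds with $m_*=3jN$. ∎

## 8. Extension to the infinite string

We prove Theorem 3. Here neither the background nor the fixed point is needed. The equation is globally well posed in $H^s\times H^{s-1}$, with continuous flow and unit speed of propagation.

**Lemma 9.** *For every $K\ge2$ there is a solution with compactly supported data of norm at most $C/K$ in $H^s\times H^{s-1}$, such that $\|u(t_*)\|_{H^s}\ge K$ at some time $K\le t_*\le K^C$.*

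*Proof.* Use the program of Lemma 1(ii) with $K'=(C_3K)^{1+2/(s-1)}$. Take $T\ll L\ll\omega\ll\Lambda$, all of size $\mathrm{pol}(K)$. Let $v$ be the solution of Lemma 4 with $\mu=0$ and $f=0$. Since $R$ is arbitrary, $v$ is defined for all $y\le y_+$.

With new parameters $N$ and $\varepsilon=2N/\sqrt\Lambda$, the function
$$u(t,x)=\varepsilon v(\tau,y),\qquad y=y_++N(t+x),\qquad\tau=N(t-x)/\Lambda,$$
solves $u_{tt}-u_{xx}+u^3=0$. We fix $N$ by $\varepsilon N^{s-1/2}a\sqrt L=1/K$. Then $1\le N\le\Lambda^{1/3}$ and $\varepsilon\le2\Lambda^{-1/6}$.

The line $t=0$ contains the segment $I_0$ from $(\tau,y)=(0,y_+)$ to $(T,y_+-\Lambda T)$. Its domain of dependence contains the segment
$$I_1=\{\Lambda\tau+y=\Lambda T,\ 0\le y\le y_+\},$$
which lies at the time $t_*=(\Lambda T-y_+)/(2N)$.

We have $\partial_t,\partial_x=N(\partial_y\pm\Lambda^{-1}\partial_\tau)$, and we first show that the derivatives in $\tau$ are negligible. For $y\ge-\Lambda T$, $i\ge1$ and $i+i'\le k+1$, $i\le k$,
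$$|\partial_\tau^i\partial_y^{i'}v|\le\mathrm{pol}(\omega)\,\Lambda^{i/2-1/4}.\tag{8.1}$$
For $i'=0$ this follows by induction from
$$\partial_\tau^{i+1}v(\tau,y)=\partial_\tau^{i+1}v(\tau,0)-\int_0^y\partial_\tau^i(v^3).$$
Indeed Lemma 4(a) gives $\int|v|^h\,dy\le\mathrm{pol}(\omega)\Lambda^{1-h/4}$ for $0\le h\le3$. So a term with $h$ undifferentiated factors contributes the power $1-h/4+i/2-(3-h)/4=i/2+1/4$ of $\Lambda$. For $i'\ge1$, (8.1) follows by induction from the equation and Lemma 4(b).

By (8.1), every term $\Lambda^{-i}\partial_\tau^i\partial_y^{i'}v$ with $i\ge1$ has norm at most $1$ in $L^2(I_0,dy)$. For $y\ge0$, the segments $I_0$ and $I_1$ are within $y_+/\Lambda$ of $\tau=0$ and $\tau=T$ respectively. By (8.1) again, the derivatives in $y$ can be evaluated there at $\tau=0$ and $\tau=T$, with negligible error.

Integrate (5.3) over the triangle between $I_0$, $\tau=T$ and $y=0$. On the part $y\le0$ of $I_0$ this gives $\int v_y^2\le\mathrm{pol}(T)$ and $\int v^4\le\mathrm{pol}(\omega)$. The higher derivatives in $y$ are bounded by Lemma 4(b).

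Extend the Cauchy data beyond the ends of $I_0$, over a unit length in $y$, to compactly supported data. This adds $\mathrm{pol}(T)$ to the norms, because $v$ and its derivatives have that size near both ends. We obtain
$$\|(u,u_t)(0)\|_{\dot H^i\times\dot H^{i-1}}\le C\varepsilon N^{i-1/2}a\sqrt L\quad(1\le i\le k),\qquad\|u(0)\|_{L^2}^2\le\mathrm{pol}(\omega)\,\varepsilon .$$
By interpolation the data have norm at most $C/K$ in $H^s\times H^{s-1}$.

On $I_1$, Lemma 3 and Proposition 1 show that $u_x/(\varepsilon N)$ equals $\zeta_y^0(T,\cdot)$, up to a relative error $Ca^{1/4}$ in $L^2$. Test it against
$$\psi=\partial_y^k\big(\chi_0(y/L)\,\mathbf I^k[\zeta^0_y(T,\cdot)]\big),$$
where $\chi_0\ge0$ is a fixed bump function in $(0,2\pi)$. The pairing is at least $a^2L/C$. Moreover $\|\psi\|_{L^2}\le Ca\sqrt L$ and $\|\psi\|_{\dot H^{-k}}\le CK'^{-k}a\sqrt L$. Interpolation and duality give
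$$\|u(t_*)\|_{\dot H^s}\ge K'^{\,s-1}/(CK)\ge K.\qquad∎$$

Let $\alpha_s=1/(2C)$, with $C$ the exponent in Lemma 9. For $m\in\mathbb N$, let $\mathcal O_m$ be the set of data for which $\|u(t)\|_{H^s}>mt^{\alpha_s}$ at some $t>m$. This set is open.

It is also dense. To a smooth compactly supported datum add a distant translate of the datum of Lemma 9, with $K$ large. Up to the time $t_*$ the two solutions have disjoint supports, so their sum is a solution. Its norm at $t_*$ is at least $K/2$ if the translation is large enough, while $t_*^{\alpha_s}\le\sqrt K$. Baire's theorem applied to $\bigcap_m\mathcal O_m$ proves Theorem 3.

## Appendix A1. Proof of Lemma 6

For odd functions, (6.1) is the zeroth order Q equation of [13], and the nondegeneracy of its first solution is known [3], [24]. We include a short proof which avoids elliptic functions.

Let $Z(A)=\frac14\langle A^4\rangle+\frac34\langle A^2\rangle^2$. By compactness, $Z(A)/\langle A'^2\rangle^2$ has a maximizer $A_0$ among zero-mean functions. We normalize it by $6\langle A_0^2\rangle=1$. It solves (6.1) with $c_0e_0=4Z(A_0)$, and is therefore analytic. Comparison with $\sin\xi$ gives $Z(A_0)\ge\frac98e_0^2$, so that $c_0\ge\frac92e_0$.

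We have $\|A_0\|_\infty^2\le\frac{\pi^2}3e_0$ and $\langle A_0^2\rangle\le e_0$. If $h\neq0$ has no modes $0,\pm1$, then $\langle A_0h\rangle^2\le\frac14e_0\langle h^2\rangle$, and
$$\langle h\mathcal Lh\rangle\ge\big(18-\pi^2-3-\tfrac32\big)e_0\langle h^2\rangle>0 .$$
So $\mathcal L$ has at most two nonpositive eigenvalues.

On the other hand $\mathcal LA_0'=0$ and $\mathcal LA_0=2c_0A_0''$, so $\langle A_0\mathcal LA_0\rangle<0$. Hence there is exactly one negative eigenvalue, and the kernel is spanned by $A_0'$. The condition $\langle A_0'h'\rangle=0$ means $\langle h\mathcal LA_0\rangle=0$. On this subspace $\mathcal L$ is nonnegative and degenerate only along $A_0'$. Since $\mathcal L+c_0\partial_\xi^2$ is bounded on $L^2$, (i) follows.

The derivative in (ii) is
$$(h,\dot c,\dot\varsigma)\mapsto\big(-\mathbf I[\mathcal Lh]+\dot cA_0'-\dot\varsigma A_0,\ \ 2\langle A_0'h'\rangle,\ \ \langle A_0'h\rangle\big).$$
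It is Fredholm of index zero. An element of its kernel satisfies $\mathcal Lh=\dot cA_0''-\dot\varsigma A_0'$. Pairing with $A_0'$ gives $\dot\varsigma=0$, and pairing with $A_0$ gives $\dot c=0$. Then $h=0$ by (i). ∎

## Appendix A2. Proof of Lemma 5

Extend $h$ by reflection and cutoff to a function supported in $[-1,T+1]$, with comparable norms in $L^2$ and in $H^1$. Define $v^\sharp$ by its Fourier transform in $\tau$,
$$\hat v^\sharp(\eta,y)=e^{i(y+R)/\eta}\,\hat h(\eta).$$
This solves the equation and preserves the $L^2$ and $H^1$ norms in $\tau$.

For $y\ge-R$ the multiplier is analytic and bounded in the lower half plane. By the Paley–Wiener theorem $v^\sharp=0$ for $\tau<-1$, and therefore
$$\partial_y^{i+1}v^\sharp=-\int_{-1}^\tau\partial_y^iv^\sharp\,d\tau' .$$
The second identity (5.3), with $G=v^2/2$, gives $\int_{-R}^\infty(v^\sharp_y)^2dy\le\int h^2d\tau$. The bounds on the higher derivatives follow by induction.

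Suppose that $\hat h$ is supported where $|\eta|$ is of order $1$. The phase $1/\eta$ has nonvanishing second derivative, so the kernel of the localized propagator decays like $|y|^{-1/2}$. The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality give $\|v^\sharp\|_{L^4_yL^\infty_\tau}\le C\|h\|_{L^2}$. By scaling, for $|\eta|$ of order $\eta_0$ the constant is $C\eta_0^{3/4}$. For general $h$, summing
$$\eta_0^{3/4}\min\{\|h\|_{L^2},\ \eta_0^{-1}\|h\|_{H^1}\}$$
over dyadic $\eta_0$ gives (5.5). ∎
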